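\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\title{Super-strong approximation in random towers of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20E08, 05C48; Secondary 20P05, 20E18, 60B20}

\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\Z}{{\mathbf{Z}}}
\newcommand{\C}{{\mathbf{C}}}
\newcommand{\E}{{\mathbf{E}}}
\renewcommand{\P}{{\mathbf{P}}}
\newcommand{\w}{{\underline{w}}}
\newcommand{\Cay}{{\mathcal{C}}}
\newcommand{\HH}{{\mathcal{H}}}
\newcommand{\KK}{{\mathcal{K}}}
\newcommand{\XX}{{\mathcal{X}}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fix}{\operatorname{fix}}
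\newcommand{\col}{{\operatorname{col}}}
\newcommand{\norm}[1]{\Vert#1\Vert}

\begin{document}

\begin{abstract}
Let $H$ be a transitive permutation group of degree $d\ge2$ and let $W_n$ be its $n$-fold iterated wreath product. Let $\Gamma<W=\varprojlim W_n$ be generated by $m\ge2$ independent Haar-random elements. Glasner showed that the non-cyclic subgroups of $\Gamma$, acting on the levels of the $d$-ary tree, resemble Zariski dense subgroups of an arithmetic group. We extend his theorem from Schreier graphs to Cayley graphs, and we sharpen its conclusions.

\medskip
\noindent{\bf Theorem A.} Almost surely, every non-cyclic subgroup $\Delta=\langle w_1,\ldots,w_l\rangle<\Gamma$, with image $\Delta_n<W_n$, has the following properties.
\begin{itemize}
\item If $H$ is perfect, then $[W_n:\Delta_n]$ is bounded and the Cayley graphs of the groups $\Delta_n$ are expanders.
\item If $H$ is not perfect, then $\log[W_n:\Delta_n]$ has order exactly $n^2$ and these Cayley graphs are not expanders.
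\item If the $w_i$ are free generators, the new eigenvalues in the tower of Schreier graphs have absolute value at most $2\sqrt{2l-1}+o(1)$.
\end{itemize}
In particular $\overline\Delta$ always has Hausdorff dimension one. This proves a conjecture of Ab\'ert and Vir\'ag.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{From strong to super-strong approximation}
Let $\Delta<\SL_2(\Z)$ be finitely generated and Zariski dense, and fix a prime $p$. The images of $\Delta$ in the groups $\SL_2(\Z/p^n\Z)$ have bounded index. This is strong approximation. Bourgain and Gamburd \cite{BG} proved, for large $p$, that the Cayley graphs of these images are expanders. Statements of this second kind are known as {\it super-strong approximation}.

\begin{definition}
A family of finite graphs of bounded degree is an {\it expander family} if there is $c>0$ such that, in each of the graphs, every set $U$ of at most half of the vertices is joined to its complement by at least $c|U|$ edges.
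\end{definition}

Glasner \cite{Gl} found probabilistic counterparts of both phenomena for groups acting on rooted trees. His expansion theorem concerns Schreier graphs, whose size is logarithmic in the order of the acting group. He asked what happens for the Cayley graphs, for instance in iterated wreath products of alternating groups \cite[Section 6.3]{Gl}. We answer this question for every iterated wreath product of a transitive group.

\subsection{The model}
Fix a transitive group $H<\Sym(d)$ with $d\ge2$, and put $A=H/H'$. The infinite iterated wreath product $W=W(H)$ acts on the $d$-ary rooted tree $T$. On the $n$th level $L(n)$ it acts through the finite group $W_n=H\wr\cdots\wr H$.

Let $F$ be free of rank $m\ge2$, and map its generators to independent Haar-random elements of $W$. This map is almost surely injective (see Section \ref{lem:untangled}), and we identify $F$ with its image $\Gamma$. For $\Delta=\langle\w\rangle=\langle w_1,\ldots,w_l\rangle<F$ let $\Delta_n$ be the image of $\Delta$ in $W_n$. Let $Y_n(\w)$ be the Schreier graph of $\w$ on $L(n)$, and let $\Cay_n(\w)$ be the Cayley graph of $W_n$ with respect to $\w$. The latter has $[W_n:\Delta_n]$ connected components, each a Cayley graph of $\Delta_n$.

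The main theorem of \cite{Gl} says that almost surely, for every non-cyclic $\Delta$, the graphs $Y_n(\w)$ have boundedly many components. It says further that these components are expanders if $d=2$, and that $\overline\Delta$ has positive Hausdorff dimension if $H=\Z/p\Z$.

\subsection{Expansion of the Cayley graphs}\label{thm:cayley}
\begin{theorem}
Almost surely, the following hold for every finitely generated non-cyclic $\Delta=\langle\w\rangle<F$.
\begin{enumerate}
\item If $H$ is perfect, then $\overline\Delta$ is open in $W$. The graphs $\Cay_n(\w)$ have boundedly many components, and these form an expander family.
\item If $H$ is not perfect, the number of components of $\Cay_n(\w)$ is unbounded, and they do not form an expander family.
\end{enumerate}
\end{theorem}

For $d\ge5$, two random elements generate a dense subgroup of $W(\Alt(d))$ with positive probability \cite{Bh}. So with positive probability the random $4$-regular Cayley graphs of the groups $\Alt(d)\wr\cdots\wr\Alt(d)$ are all connected and form an expander family.

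\subsection{Full Hausdorff dimension}\label{thm:index}
When $H$ is not perfect, $W$ is not topologically finitely generated. We determine how much of it is missed.

\begin{theorem}
Assume that $H$ is not perfect. Almost surely, for every finitely generated non-cyclic $\Delta<F$ there are $c,C>0$ such that
$$e^{cn^2}\le[W_n:\Delta_n]\le e^{Cn^2}\qquad\text{for all large }n.$$
\end{theorem}

Note that $\log|W_n|$ has order $d^n$. Together with Theorem \ref{thm:cayley} this shows that, for every $H$, almost surely all non-cyclic subgroups of $\Gamma$ have closure of Hausdorff dimension one.

\subsection{The Ramanujan bound}\label{thm:ram}
Let $\pi_n^{\rm new}$ be the representation of $F$ on $\ell^2(L(n+1))\ominus\ell^2(L(n))$, and let $\lambda$ be the regular representation of $F$.

\begin{theorem}
For every $H$, almost surely $\norm{\pi_n^{\rm new}(f)}\to\norm{\lambda(f)}$ for all $f\in\C F$.
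\end{theorem}

Take $f=\sum(w_i+w_i^{-1})$. By Kesten's theorem \cite{Ke}, $\norm{\lambda(f)}<2l$ when $\Delta$ is non-cyclic, and $\norm{\lambda(f)}=2\sqrt{2l-1}$ when the $w_i$ are free generators. So the components of the graphs $Y_n(\w)$ are expanders for every $H$, and we obtain the exact limit of their largest new eigenvalue in absolute value.

\subsection{Earlier work, and the method}
Ab\'ert and Vir\'ag \cite{AV} proved that three random elements of $W(\Z/p\Z)$ generate a subgroup of dimension one, and conjectured in their introduction that two suffice. This is contained in the case $\Delta=\Gamma$, $m=2$ of Theorem \ref{thm:index}. Finitely generated subgroups of dimension one in general $W(H)$ are constructed in \cite{FGU}.

Rozenman, Shalev and Wigderson \cite{RSW} built expanding generating sets for the iterated wreath products of $\Alt(d)$, for $d$ large, by a recursive construction. Random Cayley graphs of bounded degree are known to expand for simple groups of Lie type of bounded rank \cite{BGGT}, and for groups $G$ whose nontrivial irreducible representations have dimension at least $|G|^\epsilon$ \cite{Sa}. The groups $W_n$ are far from this class, since they act faithfully on $O(\log|W_n|)$ points.

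Expansion of iterated random $2$-lifts goes back to Bilu and Linial \cite{BL}. Mohanty, O'Donnell and Paredes \cite{MOP} proved the Ramanujan bound, up to $\epsilon$, for a random $2$-lift of a graph whose short cycles are far apart. O'Donnell and Wu \cite{OW} extended this to matrix polynomials. For $d=2$, Theorem \ref{thm:ram} is close to their results combined with our Lemma \ref{lem:untangled}. Our proof is different and applies to all $H$. For lifts of growing degree see \cite{BC}.

Our method is as follows. Given the action on $L(j)$, the sections of the generators are independent Haar-random elements attached to the edges of a Schreier graph. A representation of $W$ then defines a randomly twisted adjacency operator. Matrix concentration bounds its norm unless the representation is very large. For a large representation we use induction from the level $(1+\gamma)j$. A spectral gap at that level implies that only a tiny fraction of the singular values at level $j$ are large. The randomness on a sparse set of edges then eliminates these. Each step loses a factor $1+O(\log j/j)$, and along a geometric sequence of levels these factors have a convergent product.

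Passing from a bound on multiplicities to a spectral gap is in the spirit of Sarnak and Xue \cite{SX}. The use of edges that a path crosses exactly once comes from \cite{AV,Gl}.

\subsection{Conventions and plan}
As in \cite{Gl}, each statement carries the number of the section that contains it. The letters $c,C$ denote positive constants that may change from line to line. Unless we say otherwise they depend only on $H$, $m$ and $\Delta$. Since $F$ has countably many finitely generated subgroups, we may always fix $\Delta$ in advance.

Section \ref{sec:main} states the main technical theorem and deduces Theorem \ref{thm:cayley}(1) and full Hausdorff dimension. Section \ref{sec:proof} proves the technical theorem and Theorem \ref{thm:ram}. Section \ref{sec:exact} completes the case of non-perfect $H$. Section \ref{sec:arith} returns to the arithmetic analogy.

\section{Background and notation}

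\subsection{Sections and edge variables}
Vertices of $T$ are words, and groups act on the right. The section $\beta(g,v)\in W$ is defined by $(vx)^g=v^gx^{\beta(g,v)}$. It satisfies
$$\beta(gg',v)=\beta(g,v)\beta(g',v^g),\qquad\beta(g,vv')=\beta(\beta(g,v),v').$$
The pointwise stabilizer of $L(j)$ is $W^{[j]}\cong W^{L(j)}$, and $W=W^{[j]}\rtimes W_j$. We use the same notation inside $W_k$. The Hausdorff dimension of $\overline\Delta$ equals $\liminf\log|\Delta_n|/\log|W_n|$ \cite{BS}.

Let $s_1,\ldots,s_m$ be the generators of $F$. Elements of $F$ are written as reduced words in the {\it letters} $s_i^{\pm1}$, and $|w|$ is the length of $w$. Let $X_j$ be the labeled Schreier graph of $F$ on $L(j)$. It has one edge from $x$ to $x^{s_i}$ for each pair $(x,i)$, and this edge may be crossed in either direction. Its {\it edge variable} is $\beta(s_i,x)$. Conditioned on $X_j$, the edge variables are independent and Haar distributed. The section $\beta(w,x)$ is the product of the edge variables, or their inverses, along the path that $w$ spells from $x$.

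\subsection{Twisted representations}\label{sec:twisted}
All representations are unitary, and those of $W$ are continuous and finite dimensional. For a representation $\rho$ of $W$ on $V$, let $F$ act on $\ell^2(L(j);V)$ by
$$(\pi_j(\rho)(w)\xi)(x)=\rho(\beta(w,x))\,\xi(x^w).$$
Thus $\pi_j^{\rm new}=\pi_j(\rho)$ when $\rho$ is the representation on functions of mean zero on $L(1)$.

We also need a version with two walkers. Let $\Omega$ be the set of ordered pairs $\omega=(x,y)$ of distinct vertices of $L(j)$. Given representations $\rho,\rho'$ on $V,V'$, put $b(w,\omega)=\rho(\beta(w,x))\otimes\rho'(\beta(w,y))$, and let $F$ act on $\HH=\ell^2(\Omega;V\otimes V')$ by
$$(\pi_j(\rho,\rho')(w)\xi)(\omega)=b(w,\omega)\,\xi(\omega^w).$$
Clearly $\pi_j(\rho,\rho')\cong\pi_j(\rho',\rho)$ and $\pi_j(\rho)\subset\pi_j(\rho,1)$. The restriction of $\pi_j(\rho,\rho')$ to $\Delta$ contains the representation induced from $b(\cdot,\omega)$ on the stabilizer $\St_\Delta(\omega)$.

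\subsection{Spectral gap}\label{sec:gap}
A family of representations of a group with finite generating set $S$ {\it has a gap} if there is $\epsilon>0$ such that $\sum_{s\in S}\norm{\pi(s)\xi-\xi}^2\ge\epsilon\norm\xi^2$ for all its members $\pi$ and all $\xi$. This does not depend on $S$. If a family induced from a fixed subgroup of finite index has a gap, so does the inducing family. By the Cheeger inequalities, the components of a sequence of Schreier graphs are expanders exactly when the orthogonal complements of the invariant functions have a gap.

Suppose that $a,b$ freely generate a group. Let $\Sigma_\ell$ be the uniform probability measure on the reduced words of length $\ell$ in $a,b$. For a representation $\pi$ define $\theta=\theta(\pi)\in[3^{-1/2},1]$ by
$$\tfrac34\big(\theta+\tfrac1{3\theta}\big)=\max\big\{\norm{\pi(\Sigma_1)},\tfrac{\sqrt3}2\big\}.$$
The recursion $\Sigma_1\Sigma_\ell=\frac34\Sigma_{\ell+1}+\frac14\Sigma_{\ell-1}$ shows that, for $\ell\ge1$, $\Sigma_\ell$ is a polynomial in $\Sigma_1$ whose value at $x$ is
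$$\tfrac34(z_1^\ell+z_2^\ell)+\tfrac12\sum_{0<i<\ell}z_1^iz_2^{\ell-i},\qquad\text{where }z_1+z_2=\tfrac43x,\quad z_1z_2=\tfrac13.$$
Consequently
\begin{equation}\label{eq:spheres}
\norm{\pi(\Sigma_\ell)}\le(\ell+2)\theta^\ell,\qquad\text{and}\qquad\norm{\pi(\Sigma_\ell)}\ge\tfrac34\theta^\ell\ \text{ if }\theta>3^{-1/2}.
\end{equation}

\subsection{Two matrix inequalities}
We use the matrix Hoeffding and Chernoff inequalities \cite[Theorems 1.3 and 1.1]{Tr}.

Let $Q_x$ be independent $n\times n$ matrices of mean zero. Suppose that $Q_xQ_x^*\le A_x$ and $Q_x^*Q_x\le A_x'$ for deterministic matrices with $\norm{\sum A_x},\norm{\sum A_x'}\le\sigma^2$. Then $\P(\norm{\sum Q_x}\ge t)\le2ne^{-t^2/8\sigma^2}$, and hence
\begin{equation}\label{eq:hoeffding}
\Big(\E\Big\Vert\sum Q_x\Big\Vert^p\Big)^{1/p}\le C\sigma\sqrt p\qquad\text{for }p\ge\max\{2,\log2n\}.
\end{equation}
If $P_i$ are independent random orthogonal projections in dimension $n$ with $\norm{\sum\E P_i}\le\mu$, then
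\begin{equation}\label{eq:chernoff}
\P\Big(\Big\Vert\sum P_i\Big\Vert\ge t\Big)\le n(e\mu/t)^t\qquad\text{for }t\ge\mu.
\end{equation}

\subsection{Normal subgroups}\label{sec:normal}
We recall three standard facts.
\begin{enumerate}
\item[(a)] $W_k/W_k'\cong A^k$. Hence $[W_n:(W_n^{[i]})']=|W_i|\,|A|^{(n-i)d^i}$.
\item[(b)] A normal subgroup of $W_k$ that is not contained in $W_k^{[i]}$ contains $(W_k^{[i]})'$.
\item[(c)] For $k>t$, the $t$th derived subgroup of $W_k$ is not contained in $W_k^{[t+1]}$.
\end{enumerate}
For (b), suppose that $g$ moves $v\in L(i)$. As $y,z$ range over the elements supported below $v$, the commutators $[[y,g],z]$ range over all commutators of such elements. Now use transitivity. For (c), the group $W_k'\cap W_k^{[1]}$ contains the elements $(y,y^{-1},1,\ldots,1)$, so it projects onto $W_{k-1}$, and induction applies. The three facts together give $[W_k:W_k'']\le e^{Ck}$.

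\subsection{Representations of wreath products}\label{lem:count}
Write $W_k=W_{k-h}\wr W_h$. Every irreducible representation $\rho$ of $W_k$ arises as follows \cite[Chapter 4]{JK}. Choose irreducible representations $\rho_v$ of $W_{k-h}$ for $v\in L(h)$. Let $K<W_h$ be the stabilizer of this tuple, and let $\tau$ be an irreducible representation of $K$. Then $\rho$ is induced from the representation $(\bigotimes\rho_v)\otimes\tau$ of $W_k^{[h]}\rtimes K$, where $K$ permutes the tensor factors. In particular
$$\dim\rho=[W_h:K]\dim\tau\prod\dim\rho_v\le|W_h|\prod\dim\rho_v.$$
The character of $\bigotimes\rho_v$ at $g$ is a product over the cycles of $g$ on $L(h)$. A cycle through $v$ of length $i$ contributes $\chi_{\rho_v}(\beta(g^i,v))$.

For perfect $H$ the next lemma is due to Bartholdi and de la Harpe \cite{BH}.

\begin{lemma}
The group $W_k$ has at most $(2D)^{C(1+k\log|A|)}$ irreducible representations of dimension at most $D$.
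\end{lemma}
\begin{proof}
Define $s$ by $2^s=4|H|^2(|A|^k+1)^d$. Let $\zeta_i$ be the sum of $(\dim\rho)^{-s}$ over the irreducible representations of $W_i$ of dimension at least $2$. Use the above description with $h=1$. Either $[H:K]\dim\tau\ge2$, or all the $\rho_v$ are equal and have dimension at least $2$. Hence
$$\zeta_{i+1}\le|H|\big(2^{-s}(|A|^i+\zeta_i)^d+\zeta_i^d\big).$$
By induction $\zeta_i\le1/(2|H|)$ for $i\le k$. So the number in question is at most $|A|^k$ for $D=1$, and at most $|A|^k+D^s$ in general.
\end{proof}

\section{The main technical result and its applications}\label{sec:main}

\subsection{A spectral gap for two walkers}\label{thm:technical}
\begin{theorem}
Let $\Delta<F$ be non-cyclic. There are $\gamma>0$ and free generators $a,b$ of a subgroup of $\Delta$ such that the following holds almost surely for all large $j$. If $k\log|A|\le d^{\gamma j}$, and $\rho,\rho'$ are irreducible representations of $W_k$ that are not both trivial, then
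$$\norm{\pi_j(\rho,\rho')(a+a^{-1}+b+b^{-1})}\le3.8.$$
\end{theorem}
When $H$ is perfect there is no restriction on $k$. A single level $j$ then serves for all the representations of $W\times W$.

\subsection{Tensoring with a small representation}\label{lem:tensor}
In this section and the next, $H$ is perfect. Let $\Lambda$ be finitely generated and let $I$ be a finite set. Call a homomorphism $\psi:\Lambda\to W^I$ {\it expanding} if the representations $\sigma\circ\psi$, with $\sigma$ irreducible of sufficiently large dimension, have a gap.

By Lemma \ref{lem:count} this leaves out only finitely many $\sigma$. So the closure $U$ of the image of an expanding homomorphism has finite index $N=\sum_\sigma\dim\sigma\cdot\dim\sigma^U$. Moreover the orthogonal complements of the $U$-invariant vectors, in all representations of $W^I$, have a gap.

The following argument is familiar from the theory of quantum expanders \cite{Pi}.

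\begin{lemma}
Let $\psi$ be expanding. Consider the representations $(\sigma\circ\psi)\otimes\tau$, where $\sigma$ is an irreducible representation of $W^I$ and $\tau$ is any representation of $\Lambda$ with $\dim\tau\le\dim\sigma/(4N)$. This family has a gap.
\end{lemma}
\begin{proof}
View a unit vector of such a representation as an operator $\xi$ with values in the space of $\sigma$. It has rank at most $\dim\tau$ and Hilbert--Schmidt norm $\norm\xi_2=1$. Put $P=(\xi\xi^*)^{1/2}$. If a generator moves $\xi$ by at most $\epsilon$, then it moves $\xi\xi^*$ by at most $2\epsilon$ in trace norm. The Powers--St{\o}rmer inequality $\norm{P-P'}_2^2\le\norm{P^2-P'^2}_1$ for positive operators \cite{PS} shows that it moves $P\in\sigma\otimes\overline\sigma$ by at most $\sqrt{2\epsilon}$.

Let $P_0$ be the average of the $U$-conjugates of $P$. Its eigenspaces are $U$-invariant, so by Frobenius reciprocity they have dimension at least $\dim\sigma/N$. Therefore
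$$\norm{P_0}_2^2=\tr(PP_0)\le\norm P_1\norm{P_0}\le\sqrt{\dim\tau}\sqrt{N/\dim\sigma}\,\norm{P_0}_2\le\tfrac12\norm{P_0}_2.$$
Thus $P-P_0$ has norm at least $\frac12$ and is orthogonal to the invariant vectors. So the generators cannot all move it by an arbitrarily small amount.
\end{proof}

It follows that the restriction of an expanding homomorphism to a subgroup $\Lambda_0$ of finite index is expanding. Indeed, restricting a representation to $\Lambda_0$ and inducing back amounts to tensoring with $\ell^2(\Lambda_0\backslash\Lambda)$.

\subsection{Expansion for perfect groups}
We now pass from pairs of vertices to a whole level. A similar passage, from pairwise to joint uniformity, appears in \cite{GV,DLV}.

\begin{proof}[Proof of Theorem \ref{thm:cayley}(1)]
It suffices to show that the inclusion $\Delta\to W$ is expanding. Fix a level $j$ at which Theorem \ref{thm:technical} holds, and put $\Lambda=\Delta\cap W^{[j]}$. For $I\subset L(j)$ let $\psi_I:\Lambda\to W^I$ be given by the sections at the vertices of $I$. We claim that $\psi_I$ is expanding whenever $|I|\ge2$.

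If $I=\{x,y\}$, then Theorem \ref{thm:technical} and Section \ref{sec:twisted} show that the sections at $x,y$ define an expanding homomorphism on $\St_\Delta(x,y)$. Now restrict it to $\Lambda$.

Let $|I|\ge3$, and let $\sigma=\bigotimes_{v\in I}\rho_v$ be irreducible. Let $\tau$ be a factor of smallest dimension, and let $\sigma'$ be the product of the other factors. Then $\dim\tau\le\sqrt{\dim\sigma'}$ and $\dim\sigma'\ge(\dim\sigma)^{2/3}$. So when $\dim\sigma$ is large, the induction hypothesis and Lemma \ref{lem:tensor} apply to $\sigma'\otimes\tau$. This proves the claim.

Finally, an irreducible representation of $W$ of dimension $D$ restricts on $W^{[j]}$ to a sum of irreducible representations of dimension at least $D/|W_j|$. The claim for $I=L(j)$ completes the proof.
\end{proof}

\subsection{A first bound on the index}\label{prop:crude}
Now $H$ is arbitrary again.

\begin{proposition}
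Let $\Delta<F$ be non-cyclic. There is $C$ such that almost surely, for all large $n$, we have $\Delta_n\supset(W_n^{[i]})'$ with $i=\lceil C\log n\rceil$.
\end{proposition}
By Section \ref{sec:normal}(a) this gives $\log[W_n:\Delta_n]\le n^{O(1)}$, which already proves that $\overline\Delta$ has dimension one.

\begin{proof}
Choose $j$ of order $\log n$ with $n\log|A|\le d^{\gamma j}$, and put $k=n-j$. Let $x\ne y$ be vertices of $L(j)$. By Theorem \ref{thm:technical}, the image of $\St_\Delta(x,y)$ in $W_k\times W_k$ fixes no nonzero vector in a nontrivial irreducible representation. So this image is the whole group.

Fix $x$, and put $\Lambda=\Delta_n\cap W_n^{[j]}$. For $I\subset L(j)\setminus\{x\}$ define
$$N(I)=\{\beta(g,x):g\in\Lambda,\ \beta(g,y)=1\text{ for all }y\in I\}<W_k.$$
The group $\Lambda$ is normal in $\Delta_n$ and has index at most $|W_j|$. So, by the previous paragraph, $N(\{y\})$ is a normal subgroup of $W_k$ of index at most $|W_j|<|W_{j+1}|$. By \ref{sec:normal}(b) it contains $(W_k^{[j+1]})'$.

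Clearly $N(I\cup I')\supset[N(I),N(I')]$. Put $t=\lceil j\log_2d\rceil$. Then $N(L(j)\setminus\{x\})$ contains the $(t+1)$st derived subgroup of $W_k^{[j+1]}$. It is also normal in $W_k$. By \ref{sec:normal}(c) and (b) it contains $(W_k^{[j+t+3]})'$. Since $x$ was arbitrary, $\Delta_n\supset(W_n^{[2j+t+3]})'$.
\end{proof}

\section{Proof of the main technical theorem}\label{sec:proof}

\subsection{Short cycles are far apart}\label{lem:untangled}
\begin{lemma}
There is $c_0>0$ such that almost surely, for all large $j$, any two elements of $F$ of length at most $c_0j$ with a common fixed vertex in $L(j)$ commute.
\end{lemma}
\begin{proof}
Fix non-commuting $u,w$. For a common fixed vertex $x\in L(i)$, let $G(x)\subset X_i$ be the union of the two closed paths that they spell from $x$. This graph is connected and has non-abelian fundamental group, so it has more edges than vertices. Give $x$ the weight $(4d)^{-n(x)}$, where $n(x)$ is the number of vertices of $G(x)$. Let $Z_i$ be the total weight on $L(i)$.

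If a child $x'$ of $x$ is fixed by $u$ and $w$, then $G(x')$ maps onto $G(x)$. There are at most $d$ such children with $n(x')>n(x)$. Each of the others corresponds to a choice of one child for each vertex of $G(x)$, compatible with all the edges. Given $X_i$, each edge is compatible with a given choice with probability $1/d$, independently, because $H$ is transitive. So the expected number of these children is at most $1/d$. It follows that $\E Z_{i+1}\le(\frac14+\frac1d)\E Z_i\le\frac34\E Z_i$.

Hence $u,w$ have a common fixed vertex in $L(j)$ with probability at most $(4d)^{|u|+|w|}(3/4)^j$. For small $c_0$, a union bound and the Borel--Cantelli lemma finish the proof.
\end{proof}

In particular $F\to W$ is almost surely injective, since a nontrivial kernel would be non-abelian.

From now on $j$ is large, and we condition on a graph $X_j$ that satisfies the conclusion of the lemma. Probabilities refer to its edge variables. Put $r=\lfloor c_0j/4\rfloor$ and $J=8r+1$. The words of length at most $4r$ that fix a given vertex lie in a cyclic group. Therefore
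\begin{equation}\label{eq:J}
\#\{w:|w|\le2r,\ x^w=y\}\le J\qquad\text{for all }x,y\in L(j).
\end{equation}

\subsection{Trajectories}\label{lem:simple}
Fix $\rho,\rho'$ and write $\pi=\pi_j(\rho,\rho')$. A {\it trajectory} is a pair $(\omega,w)\in\Omega\times F$. It consists of the two paths in $X_j$ that $w$ spells from the two entries of $\omega$. It is {\it simple} if these paths visit $2(|w|+1)$ distinct vertices.

Let $[\omega,w]$ be the operator on $\HH$ whose only nonzero block is $b(w,\omega)$, in position $(\omega,\omega^w)$. Thus $\pi(w)=\sum_\omega[\omega,w]$. For a set $E$ of edges, $\pi^E(w)$ denotes the same sum over the trajectories that avoid $E$. We extend $\pi^E$ linearly to $\C F$.

\begin{lemma}
Let $f$ be supported on words of length at most $r$, and let $|z(\omega,w)|\le|f(w)|$. Then the sum of $z(\omega,w)[\omega,w]$ over the non-simple trajectories has norm at most $Cj^4\norm f_2$.
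\end{lemma}
\begin{proof}
For each non-simple trajectory choose a factorization $w=uu_0u'$, without cancellation and with $u_0\ne1$, such that $x^u=y^{uu_0}$ for some entries $x,y$ of $\omega$, possibly equal. It suffices to bound by $4J\norm f_2$ the part of the sum in which the three lengths are prescribed.

The element $g=uu_0u^{-1}$ takes $y$ to $x$. So by \eqref{eq:J} there are at most $4J$ possibilities for $g$, given $\omega$. The word $u$ is a prefix of the infinite reduced word $\lim g^n$. Hence $g$ determines $u$ and $u_0$. In the same way, the endpoint $\omega^w$ leaves at most $4J$ possibilities for $u''=u_0u'$.

Group the trajectories according to $\zeta=\omega^u$. The matrix coefficient of our operator between $\xi$ and $\xi'$ is at most
$$\sum_\zeta\sum_{u,u''}|f(uu'')|\,\norm{\xi'(\zeta^{u^{-1}})}\,\norm{\xi(\zeta^{u''})},$$
where $u$ and $u''$ range over the prefixes and suffixes that occur with $\zeta$. By Cauchy--Schwarz this is at most
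$$\norm f_2\Big(\sum_{\zeta,u}\norm{\xi'(\zeta^{u^{-1}})}^2\Big)^{1/2}\Big(\sum_{\zeta,u''}\norm{\xi(\zeta^{u''})}^2\Big)^{1/2}\le4J\norm f_2\norm{\xi'}\norm\xi.\qedhere$$
\end{proof}

\subsection{Decoupling one letter}\label{lem:decouple}
Fix a letter $s$ and a set of edges $E_0$. Let $f$ be supported on words of length at most $r$, each with a chosen factorization $usu'$ without cancellation.

Color the edges of $X_j$ independently. An edge receives color $1$ with probability $\delta=1/(4r)$, receives color $2$ with probability $\delta$, and otherwise stays uncolored. We write $\E_\col$ for the average over colorings. Let $E$ be the union of $E_0$ and the colored edges. Let $M$ be the sum of $[\omega,s]$ over the one-step trajectories that avoid $E_0$, whose first edge has color $1$ and whose second edge has color $2$. Put $\nu(u)=(1-2\delta)^{2(r-|u|)}\le1$, and define
$$Q=\sum_{usu'}f(usu')\,\nu(u)\nu(u')\,\pi^E(u)M\pi^E(u').$$

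\begin{lemma}
For all values of the edge variables, $\norm{\pi^{E_0}(f)}\le Cj^6(\norm f_2+\E_\col\norm Q)$.
\end{lemma}
\begin{proof}
A simple trajectory that avoids $E_0$ appears in $Q$ with probability $\delta^2(1-2\delta)^{2|u|+2|u'|}$. Its coefficient in $\E_\col Q$ is therefore $\epsilon f(usu')$, where $\epsilon=\delta^2(1-2\delta)^{4r}\ge cj^{-2}$. So $\pi^{E_0}(f)-\epsilon^{-1}\E_\col Q$ involves only non-simple trajectories, with coefficients bounded by $Cj^2|f|$. Apply Lemma \ref{lem:simple}.
\end{proof}

\subsection{Representations of moderate dimension}\label{prop:small}
We first prove a random version of Haagerup's inequality \cite{Ha}.

\begin{proposition}
For every $\eta>0$ there is $\gamma_0>0$ such that the following holds for large $j$. Suppose that $\rho$ has no invariant vectors and that $\log(2\dim\HH)\le e^{\gamma_0j}$. If $f$ is supported on words of length at most $r$, then
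$$\P\big(\norm{\pi(f)}>e^{\eta j}\norm f_2\big)\le\exp(-e^{\gamma_0j}).$$
\end{proposition}
\begin{proof}
Put $p=e^{\gamma_0j}$. For $q\le r$ let $K_q\ge1$ be the least constant such that $(\E\norm{\pi^{E_0}(f)}^p)^{1/p}\le K_q\norm f_2$ for all $E_0$ and all $f$ supported on words of length at most $q$. Trivially $K_q\le(2m+1)^{q/2}$. We claim that
\begin{equation}\label{eq:halving}
K_q\le Cj^7\sqrt p\,K_{\lfloor q/2\rfloor}.
\end{equation}
Remove the identity from the support of $f$, and factor each word at a middle letter. Splitting $f$ into $2m$ parts, we may assume that this letter is always $s$. Fix a coloring, and condition on all the edge variables except those of color $1$.

Let $P_x$ be the projection onto the pairs with first entry $x$. Let $Q_x$ be obtained from $Q$ by replacing $M$ with $P_xM$, so that $Q=\sum Q_x$. The operator $Q_x$ depends only on the variable of the $s$-edge at $x$. So these operators are independent. They have mean zero, because $\rho$ has no invariant vectors. Write
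$$Q_x=\sum_{u'}B_{u'}P_x\cdot P_xM\pi^E(u'),\qquad B_{u'}=\sum_uf(usu')\nu(u)\nu(u')\pi^E(u).$$
The contraction $P_xM\pi^E(u')$ sees only the pairs with first entry $x^{su'}$. By \eqref{eq:J}, the column formed by these contractions has norm at most $\sqrt J$. Hence
$$Q_xQ_x^*\le J\sum_{u'}B_{u'}P_xB_{u'}^*.$$
The right side is fixed by our conditioning, and its sum over $x$ has norm at most $J\sum\norm{B_{u'}}^2$. There is a symmetric bound for $Q_x^*Q_x$ in terms of $B'_u=\sum_{u'}f(usu')\nu(u)\nu(u')\pi^E(u')$. So \eqref{eq:hoeffding} applies with
$$\sigma^2=J\sum_{u'}\norm{B_{u'}}^2+J\sum_u\norm{B'_u}^2.$$
Now integrate over the remaining variables. The triangle inequality in $L^{p/2}$ gives $(\E\sigma^p)^{2/p}\le2JK_{\lfloor q/2\rfloor}^2\norm f_2^2$. Lemma \ref{lem:decouple} yields \eqref{eq:halving}.

Iterating $t$ times, we get $K_r\le(Cj^7\sqrt p)^t(2m+1)^{r/2^{t+1}}$. Choose $t$ large and then $\gamma_0$ small, so that $eK_r\le e^{\eta j}$ for large $j$. Markov's inequality completes the proof.
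\end{proof}

\subsection{The Ramanujan bound}\label{thm:strong}
Theorem \ref{thm:ram} is a special case of the following.

\begin{theorem}
Let $\rho$ be a nonzero representation of $W$ without invariant vectors. Almost surely $\norm{\pi_j(\rho)(f)}\to\norm{\lambda(f)}$ for all $f\in\C F$.
\end{theorem}
\begin{proof}
Let $f=f^*$. Choose $k\ge c(f)j$ such that $f^k$ is supported on words of length at most $r$. For each $\eta>0$, Proposition \ref{prop:small} shows that almost surely, for large $j$,
$$\norm{\pi_j(\rho)(f)}^k\le e^{\eta j}\norm{f^k}_2\le e^{\eta j}\norm{\lambda(f)}^k.$$
So $\limsup\norm{\pi_j(\rho)(f)}\le\norm{\lambda(f)}$. Passing to $f^*f$ and approximating the coefficients by rationals, we get this for all $f$ simultaneously. Every ultralimit of the seminorms $\norm{\pi_j(\rho)(\cdot)}$ is then a nonzero $C^*$-seminorm on $C_r^*(F)$. This algebra is simple \cite{Po}, so the ultralimit is the reduced norm.
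\end{proof}

\subsection{Dominating characters by permutation characters}\label{lem:dominate}
To treat large representations we need two facts about characters.

\begin{lemma}
There is $c>0$ with the following property. To each irreducible representation $\rho$ of $W_k$, of dimension $D$, one can attach a $W_k$-set $\Xi_\rho$ of size $D$ such that:
\begin{itemize}
\item $|\chi_\rho(g)|\le\fix_\rho(g)$, the number of fixed points of $g$ in $\Xi_\rho$;
\item the number of orbits in $\Xi_\rho$ is $\alpha(\rho)D$, where $\alpha(\rho)\le(|H|/D)^c$.
\end{itemize}
\end{lemma}
\begin{proof}
For $k=0$ take a point. Otherwise describe $\rho$ as in Section \ref{lem:count} with $h=1$, and write $D_v=\dim\rho_v$ and $\alpha_v=\alpha(\rho_v)$. Let $\Xi_\rho$ be induced from $\prod\Xi_{\rho_v}\times\{1,\ldots,\dim\tau\}$. Here $K$ permutes the factors $\Xi_{\rho_v}$, and the action on the last factor is trivial. The first assertion follows by induction from the character formula.

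Burnside's lemma gives
$$\alpha(\rho)=\frac1{|H|}\sum_{g\in K}\ \prod_{\text{cycles }z\text{ of }g}\alpha_zD_z^{1-|z|},$$
where $\alpha_z,D_z$ are the common values of $\alpha_v,D_v$ on $z$. Since $\alpha_v\ge1/D_v$, each product is at most $\prod_v\alpha_v$.

Define $c$ by $|H|^{-(d+2)c}=\frac34$. We show by induction that either $\alpha(\rho)=1$ and $D\le|H|$, or else $|H|D\le\alpha(\rho)^{-1/c}$. Recall that $D\le|H|\prod D_v$, and note that all the $\rho_v$ are equal when $K=H$.

If $K=H$ and $D_v=1$, the first alternative holds. If $K=H$ and $\alpha_v<1$, then
$$|H|D\le\prod(|H|D_v)\le\prod\alpha_v^{-1/c}\le\alpha(\rho)^{-1/c}.$$
In the remaining cases $\alpha(\rho)\le\frac34\prod\alpha_v$. This is clear if $K\ne H$. If $K=H$, $\alpha_v=1$ and $D_v\ge2$, it holds because each $g\ne1$ contributes at most $\frac12$ to the sum. Hence $|H|D\le|H|^{d+2}\prod\alpha_v^{-1/c}\le\alpha(\rho)^{-1/c}$.
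\end{proof}

\subsection{Following one heavy vertex}\label{lem:heavy}
\begin{lemma}
Let $\rho$ be an irreducible representation of $W_k$ of dimension $D$, and let $1\le h\le k$. There is a permutation representation $\varpi$ of $W_{k-h}$, whose invariant vectors make up a fraction $\alpha\le CD^{-c/d^h}$ of its dimension, such that
$$\frac{|\chi_\rho(g)|}D\le\alpha+d^{-h}\sum_{v\in L(h),\ v^g=v}\frac{\chi_\varpi(\beta(g,v))}{\dim\varpi}\qquad\text{for all }g\in W_k.$$
\end{lemma}
\begin{proof}
Describe $\rho$ as in Section \ref{lem:count}, and choose $v_0$ so that $\rho_*=\rho_{v_0}$ has the largest dimension $D_*$. Since $|W_h|\le|H|^{d^h}$, we have $D_*\ge D^{1/d^h}/|H|$. Take $\varpi=\ell^2(\Xi_{\rho_*})$. Then $\alpha=\alpha(\rho_*)$ satisfies the stated bound, and $\alpha\ge1/D_*$.

Let $\psi$ be the normalized character of the inducing representation, extended by zero. If $g$ moves $v_0$, then $|\psi(g)|\le1/D_*$. If $g$ fixes $v_0$, then $|\psi(g)|\le\fix_{\rho_*}(\beta(g,v_0))/D_*$. Now $\chi_\rho/D$ is the average of the conjugates of $\psi$, and $W_k$ is transitive on $L(h)$. The inequality follows.
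\end{proof}

\subsection{Generators and parameters}\label{sec:param}
Take non-commuting $a_0,b_0\in\Delta$, and let $a,b$ be high powers of them. The cancellation between two of the words $a^{\pm1},b^{\pm1}$ that are not mutually inverse is bounded independently of the exponent. So each $g\in\{a^{\pm1},b^{\pm1}\}$ has a factorization $g=g_-s_gg_+$ in which the letter $s_g$ survives in every reduced product of $a^{\pm1},b^{\pm1}$. In particular $a,b$ generate a free group, and we use the notation of Section \ref{sec:gap}.

Let $\ell$ be maximal with $(2\ell+1)\max\{|a|,|b|\}\le r$, so that $\ell$ has order $j$. Choose $\eta>0$ with $e^{\eta j}\le3^{\ell/5}$ for large $j$, and let $\gamma_0$ be given by Proposition \ref{prop:small}. Put $h=\lceil\gamma j\rceil$ and $\kappa=d^h$, where $\gamma>0$ is so small that for large $j$
$$\kappa^5\le e^{\gamma_0j},\qquad\kappa^4\le3^{\ell/5}.$$
Note that $\kappa$ grows exponentially with $j$.

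Consider the pairs $(\rho,\rho')$ allowed at level $j$ in Theorem \ref{thm:technical}, with dimensions $D,D'$. By symmetry we may assume that $\rho$ is nontrivial and $D\ge D'$. By Lemma \ref{lem:count}, at most $(2D)^{C\kappa}$ of these pairs have dimensions at most $D$. Call a pair {\it small} if $\log D\le\kappa^3$, and {\it large} otherwise.

There are at most $e^{C\kappa^4}$ small pairs. Apply Proposition \ref{prop:small} to $\Sigma_\ell$, for which $\norm{\Sigma_\ell}_2\le3^{-\ell/2}$. With probability at least $1-e^{C\kappa^4-\kappa^5}$, all small pairs satisfy $\norm{\pi(\Sigma_\ell)}\le3^{-3\ell/10}$. By \eqref{eq:spheres} this gives
\begin{equation}\label{eq:small}
\theta(\pi)\le3^{-1/5}\qquad\text{for all small pairs.}
\end{equation}

Now fix a large pair of representations of $W_k$. Then $k>h$, since $D>|W_h|$. Splitting a word in $a,b$ at its middle generator gives
$$\Sigma_{2\ell+1}=\tfrac14\sum_gf_g\,s_g\,f_g'.$$
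Here $f_g$ is the uniform probability measure on the $3^\ell$ elements $ug_-$, where $u$ has length $\ell$ in $a,b$ and does not end in $g^{-1}$. The measure $f_g'$ is defined symmetrically. No cancellation occurs around $s_g$.

We apply Lemma \ref{lem:decouple} to $f=f_gs_gf_g'$ with $E_0=\emptyset$. Then $\norm f_2=3^{-\ell}$ and
$$Q=BMB',\qquad B=\pi^E(\nu f_g),\qquad B'=\pi^E(\nu f_g'),$$
where $\nu f_g$ is the pointwise product. The three factors are contractions, and $B,B'$ involve only the variables of uncolored edges. Put
$$p=\lceil\kappa^{-2}\log D\rceil>\kappa,\qquad R=\lfloor3\cdot4^{-p}d^{2j}DD'\rfloor.$$
Let $\Pi$ be the projection onto the top $R$ left singular vectors of $B$, and let $\Pi'$ be the projection onto the top $R$ right singular vectors of $B'$. Ties are broken by a fixed rule. Then
\begin{equation}\label{eq:split}
\norm Q\le\norm{(1-\Pi)B}\,\norm{B'(1-\Pi')}+\norm{\Pi Q}+\norm{Q\Pi'}.
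\end{equation}
The next two lemmas bound these terms.

\subsection{Few singular values are large}\label{lem:few}
The first lemma is deterministic.

\begin{lemma}
Let $\Theta\ge3^{-\ell/2}$. Suppose that $\norm{\pi_{j+h}(\sigma)(\Sigma_\ell)}\le\Theta$ for every nontrivial irreducible representation $\sigma$ of $W_{k-h}$. Then for every coloring, both $\norm{(1-\Pi)B}$ and $\norm{B'(1-\Pi')}$ are at most $3\Theta$.
\end{lemma}
\begin{proof}
We have $f_gf_g^*\le(\frac43)^2\Sigma_\ell^2$ pointwise on $F$. Expand the trace as a sum over closed trajectories, take absolute values, and bound $|\chi_{\rho'}|$ by $D'$. This gives
$$\tr(BB^*)^p\le(\tfrac43)^{2p}d^jD'\sum_w\Sigma_\ell^{2p}(w)\sum_{x\in L(j),\ x^w=x}|\chi_\rho(\beta(w,x))|.$$
Insert Lemma \ref{lem:heavy}. Since $\beta(\beta(w,x),v)=\beta(w,xv)$, the sums over $x$ and $v$ combine into a sum over the fixed points of $w$ in $L(j+h)$. This sum is a character value of $\pi_{j+h}(\varpi)$. So
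$$\tr(BB^*)^p\le(\tfrac43)^{2p}d^{2j}DD'\Big(\alpha+\frac{\tr\pi_{j+h}(\varpi)(\Sigma_\ell)^{2p}}{\dim\pi_{j+h}(\varpi)}\Big).$$
Decompose $\varpi$ into irreducible representations. The trivial ones contribute at most $\alpha$ to the last fraction, and the others contribute at most $\Theta^{2p}$. Moreover $\log D\ge\kappa^2p/2$, so for large $j$
$$\alpha\le Ce^{-c\kappa p/2}\le3^{-\ell p}\le\Theta^{2p}.$$
Thus $\tr(BB^*)^p\le3(\frac43\Theta)^{2p}d^{2j}DD'$. Since $(4/9)^2<1/4$, at most $R$ singular values of $B$ exceed $3\Theta$. The same argument applies to $B'^*B'$.
\end{proof}

\subsection{Eliminating the remaining singular values}\label{lem:sprinkle}
The second lemma is probabilistic, and makes no assumption about deeper levels.

\begin{lemma}
With probability at least $1-D^{3-\kappa^2}$, for all four choices of $g$,
$$\E_\col\big(\norm{\Pi Q}+\norm{Q\Pi'}\big)\le Cj\,3^{-2\ell/5}.$$
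\end{lemma}
\begin{proof}
Fix $g$ and write $s=s_g$. Fix a coloring and the variables of the uncolored edges. The range of $B'\Pi'$ is then a fixed space of dimension at most $R$. Let $U(\omega)\subset V\otimes V'$ be the space of the values that its elements take at $\omega$. For $\xi$ in this range,
$$(BM\xi)(\omega)=3^{-\ell}\sum_u\nu(u)\,b(us,\omega)\,\xi(\omega^{us}).$$
The sum is over those $u$ in the support of $f_g$ for which $(\omega,u)$ avoids the colored edges and the following $s$-step has colors $1$ and $2$.

Fix $\omega=(x,y)$, and let $P_u$ be the projection onto $b(us,\omega)U(\omega^{us})$. The unitary $b(u,\omega)$ is fixed. The unitary $b(s,\omega^u)$ is the value of the irreducible representation $\rho\otimes\rho'$ at a Haar-random element of $W\times W$. By Schur's lemma $\norm{\E P_u}\le R/(DD')$.

Two words $u,\tilde u$ share a colored edge only if $x^u=x^{\tilde u}$ or $y^u=y^{\tilde u}$. By \eqref{eq:J} we can divide the words into $2J$ classes, in each of which the projections $P_u$ are independent. Apply \eqref{eq:chernoff} to each class, with $t=\kappa^4$ and $\mu=3^{\ell+1}d^{2j}4^{-p}$. Since $p>\kappa$, we have $e\mu\le e^{-p}$ for large $j$, and so $(e\mu/t)^t\le D^{-\kappa^2}$. Therefore, outside an event of probability $2Jd^{2j}D^{2-\kappa^2}$, we have $\norm{\sum_uP_u}\le2J\kappa^4$ for every $\omega$.

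For vectors $v_u$ in the ranges of the $P_u$ one has $\norm{\sum v_u}^2\le\norm{\sum P_u}\sum\norm{v_u}^2$. So outside that event
$$\norm{BM\xi}^2\le2J\kappa^4\,3^{-2\ell}\sum_{\omega,u}\norm{\xi(\omega^{us})}^2\le2J\kappa^4\,3^{-\ell}\norm\xi^2\le2J\,3^{-4\ell/5}\norm\xi^2.$$
This bounds $\norm{Q\Pi'}$. Taking adjoints gives the same bound for $\norm{\Pi Q}$.

Finally we average over the colorings. By Markov's inequality, except with probability $16J3^\ell d^{2j}D^{2-\kappa^2}\le D^{3-\kappa^2}$, the colorings for which one of these eight bounds fails have total probability at most $3^{-\ell}$. For those colorings we use $\norm Q\le1$.
\end{proof}

\subsection{The induction}
\begin{proof}[Proof of Theorem \ref{thm:technical}]
At level $j$, the total failure probability in Lemma \ref{lem:sprinkle} over all large pairs is at most
$$\sum_{D>e^{\kappa^3}}(2D)^{C\kappa}D^{3-\kappa^2}\le e^{-\kappa}.$$
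By the Borel--Cantelli lemma there is almost surely $j_0$ such that, for all $j\ge j_0$, the conclusion of Lemma \ref{lem:untangled}, the bound \eqref{eq:small}, and the conclusion of Lemma \ref{lem:sprinkle} for every large pair all hold. We also take $j_0$ large enough for the deterministic estimates above and below. Put
$$\theta_j=3^{-1/5}e^{1/\sqrt j}.$$
We prove by induction on $k$ that $\theta(\pi_j(\rho,\rho'))\le\theta_j$ for all $j\ge j_0$ with $k\log|A|\le d^{\gamma j}$, and all irreducible $\rho,\rho'$ of $W_k$ that are not both trivial.

For small pairs this is \eqref{eq:small}. Consider a large pair. The induction hypothesis applies to $W_{k-h}$ at level $j+h$. Since $\pi_{j+h}(\sigma)\subset\pi_{j+h}(\sigma,1)$, it shows by \eqref{eq:spheres} that Lemma \ref{lem:few} applies with $\Theta=(\ell+2)\theta_{j+h}^\ell$. Combining Lemma \ref{lem:decouple}, inequality \eqref{eq:split} and Lemma \ref{lem:sprinkle}, we obtain
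$$\norm{\pi(\Sigma_{2\ell+1})}\le Cj^6\big(3^{-\ell}+9\Theta^2+Cj\,3^{-2\ell/5}\big)\le Cj^8\,\theta_{j+h}^{2\ell+1}.$$
Using \eqref{eq:spheres} again, and recalling that $\ell$ has order $j$ and $h\ge\gamma j$, we get
$$\theta(\pi)\le\theta_{j+h}\exp\Big(\frac{C\log j}j\Big)\le3^{-1/5}\exp\Big(\frac1{\sqrt{(1+\gamma)j}}+\frac{C\log j}j\Big)\le\theta_j.$$
This completes the induction. For large $j$ we have $\theta_j\le0.85$, which gives $\norm{\pi(\Sigma_1)}\le0.95$.
\end{proof}

\section{The exact order of the index}\label{sec:exact}

In this section $H$ is not perfect, and $\Delta$ is finitely generated and non-cyclic. The remaining assertions are invariant under conjugation. So we may assume that the Stallings graph \cite{St} of $\Delta$ has no vertex of degree one.

\subsection{Many independent loops}\label{lem:loops}
For a vertex $z$, let $\Delta^z$ be the subgroup of $\Delta$ that fixes every grandchild of $z$. The next lemma is a quantitative version of \cite[Theorem 4.4]{Gl}, which provides any fixed number of loops.

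\begin{lemma}
Almost surely there is a random $c>0$ such that the following holds for all large $j$ and all $z\in L(j)$. The $\Delta$-orbit of $z$ has at least $cd^j$ points. There are a set $E$ of at least $cd^j$ edges of $X_j$ and elements $w_e\in\Delta^z$, for $e\in E$, such that the path spelled by $w_e$ from $z$ crosses $e$ exactly once and crosses no other edge of $E$.
\end{lemma}
\begin{proof}
Let $F$ act on $L(j)\times W_2$ by means of the sections, so that $\Delta^z$ is the stabilizer of $(z,1)$ in $\Delta$. The corresponding representation is $\ell^2(L(j))\oplus\pi_j(\rho)$, where $\rho$ is the complement of the constants in $\ell^2(W_2)$. By Theorem \ref{thm:strong} and Kesten's theorem, there is a level $j_0$ such that the complements of $\ell^2(L(j_0))$ in these representations, for $j\ge j_0$, have a gap for $\Delta$. So the $\Delta$-orbits are the preimages of the orbits in $L(j_0)$, and their Schreier graphs are expanders.

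Let $Z$ be the Stallings graph of $\Delta^z$. It covers the Stallings graph of $\Delta$, so it has no vertex of degree one. It is obtained from the Schreier graph of the orbit of $(z,1)$ by bounded local changes, so the graphs $Z$ are expanders, say with constant $\epsilon$. There is a label-preserving immersion $Z\to X_j$ that sends the base point to $z$. Its fibers are bounded, so its image has at least $cd^j$ edges.

Fix an integer $q>1/\epsilon$. Almost surely each nontrivial word fixes finitely many vertices \cite[Proposition 4.1]{AV}, so $X_j$ has girth greater than $4q$ for large $j$. Choose greedily a set $E$ of edges in the image of $Z$, at pairwise distances greater than $4q$, with $|E|\ge cd^j$ for a smaller $c$. Let $\tilde E$ be its preimage in $Z$. No reduced path in $Z$ of length between $2$ and $4q$ both begins and ends with an edge of $\tilde E$.

We claim that $Z\setminus\tilde E$ is connected. Otherwise let $U$ be a smallest component. Continue each boundary edge of $U$ into $U$ by a reduced path of length $q$. By the property just stated, these paths stay in $U$, do not meet themselves, and are disjoint. So $U$ has at most $|U|/q$ boundary edges, which contradicts expansion.

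For $e\in E$, choose a lift in $\tilde E$ and close it up through $Z\setminus\tilde E$ to a loop at the base point. Let $w_e$ be the label of this loop.
\end{proof}

\subsection{The upper bound}
Let $C$ be the constant of Proposition \ref{prop:crude}. Put $i_1=\lceil C\log n\rceil$, $i_2=\lceil C\log i_1\rceil$ and $G=\Delta_{i_1}$. Almost surely, for large $n$,
\begin{equation}\label{eq:twoscales}
\Delta_n\supset(W_n^{[i_1]})',\qquad G\supset(W_{i_1}^{[i_2]})'.
\end{equation}
Let $\XX$ be the group of linear characters of $W_{n-i_1}$, so that $|\XX|\le|A|^n$. A linear character of $W_n^{[i_1]}$ is a function $\chi:L(i_1)\to\XX$, written $v\mapsto\chi_v$. Let $\KK$ be the group of those that are trivial on $\Delta_n\cap W_n^{[i_1]}$. It is invariant under the permutation action of $G$. By \eqref{eq:twoscales},
\begin{equation}\label{eq:K}
[W_n:\Delta_n]=[W_{i_1}:G]\,|\KK|\le\exp\big((\log n)^{O(1)}\big)|\KK|.
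\end{equation}
Say that $\chi\ne1$ is {\it local at $z\in L(j)$}, where $j+2\le i_1$, if it is supported below $z$ and is constant below each grandchild of $z$. At most $|A|^{d^2n}$ characters are local at a given $z$.

\medskip\noindent{\it Step 1: few characters come from level $i_1$.}
Let $z\in L(j)$ with $i_2\le j\le i_1-2$, and let $G^z$ be the image of $\Delta^z$ in $W_{i_1}$. We show that, for large $n$, the second inclusion in \eqref{eq:twoscales} implies that $G^z$ has at most $e^n$ linear characters.

Let $S$ be the subtree formed by the first $i_2$ levels, the children of the ancestors of $z$, and the children and grandchildren of $z$. It has $(\log n)^{O(1)}$ vertices. Let $G_1<W_{i_1}$ be the pointwise stabilizer of the grandchildren of $z$, and let $G_0<G_1$ be the pointwise stabilizer of $S$. Then $[G_1:G_0]\le|H|^{|S|}$, and $G_0$ is a product of at most $|S|$ groups $W_k$ with $k\le i_1$. Since $G_0<W_{i_1}^{[i_2]}$, we have $G_0'<G\cap G_1=G^z$. So by Section \ref{sec:normal},
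$$[G^z:(G^z)']\le[G_1:G_0'']\le e^{Ci_1|S|}\le e^n.$$

\medskip\noindent{\it Step 2: deep local characters do not lie in $\KK$.}
Fix $c>0$, and let $\chi$ be local at $z\in L(j)$ with $j\ge i_2$. Condition on $X_{i_1}$. Assume that the second inclusion in \eqref{eq:twoscales} holds, and that the conclusion of Lemma \ref{lem:loops} holds at $z$ with this $c$. Both assumptions depend only on $X_{i_1}$. The formula
$$\tilde\chi(w)=\prod_{v\in L(i_1)}\chi_v(\beta(w,v))$$
defines a linear character of $\Delta^z$, because $\Delta^z$ preserves the function $\chi$. If $\chi\in\KK$, then $\tilde\chi$ factors through $G^z$.

Expand $\tilde\chi(w_e)$ in terms of the edge variables of $X_{i_1}$. It is a nontrivial character of the variables lying over $e$, multiplied by a function of the variables lying over edges outside $E$. So, given the latter variables, the values $\tilde\chi(w_e)$ are independent, and each takes any prescribed value with probability at most $\frac12$. By Step 1,
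$$\P(\chi\in\KK\mid X_{i_1})\le e^n2^{-cd^j}.$$
Let $i_0$ be minimal with $d^{i_0}\ge C_0n$. Then $i_0\ge i_2$ for large $n$. If $C_0=C_0(c)$ is large enough, then
$$\sum_{j\ge i_0}d^j|A|^{d^2n}e^n2^{-cd^j}\le e^{-n}.$$
Apply the Borel--Cantelli lemma for each rational $c$. We conclude that almost surely there is $C_0$ such that, for large $n$, no element of $\KK$ is local at a vertex of level $j\ge i_0$.

\medskip\noindent{\it Step 3: reduction to local characters.}
Suppose that some $\chi\in\KK$ is non-constant below a vertex of level at least $i_0+1$. Choose such a vertex $u$ of maximal level. Let $z$ be its parent and $u'$ a sibling. By maximality, $\chi$ is constant below every grandchild of $z$. By transitivity, some $\varsigma\in H$ changes $\chi$ when it permutes the children of $u$.

Let $g\in W_{i_1}$ permute the children of $u$ by $\varsigma$ and those of $u'$ by $\varsigma^{-1}$, with trivial sections at all these children and trivial action elsewhere. This is a commutator of two elements supported below $z$, so $g\in G$ by \eqref{eq:twoscales}. Then $\chi^g\chi^{-1}\in\KK$ is local at $z$, contrary to Step 2.

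So every element of $\KK$ is determined by at most $d^{i_0+1}\le d^2C_0n$ values, and $|\KK|\le|A|^{d^2C_0n^2}$. By \eqref{eq:K} this proves the upper bound in Theorem \ref{thm:index}. \qed

\subsection{The lower bound}
This bound holds for every subgroup with $l$ generators. Let $j$ be maximal with $ld^j\le n/2$. For $v\in L(j)$, the group $\St_\Delta(v)$ has at most $ld^j$ generators by Schreier's formula. So its sections at $v$ form a subgroup of order at most $|A|^{n/2}$ in $W_{n-j}/W_{n-j}'\cong A^{n-j}$. Therefore, for large $n$,
$$[W_n:\Delta_n]\ge[W_n^{[j]}:\Delta_n\cap W_n^{[j]}]\ge|A|^{(n/2-j)d^j}\ge e^{cn^2}.$$
This completes the proof of Theorem \ref{thm:index}. \qed

\subsection{Failure of expansion}
\begin{proof}[Proof of Theorem \ref{thm:cayley}(2)]
We have just seen that the number of components is unbounded. Let $\epsilon$ be a nontrivial linear character of $H=W_1$, regarded as a character of $W$. Put $\epsilon_k(g)=\prod_{v\in L(k)}\epsilon(\beta(g,v))$. These are linear characters of $W$. Under Haar measure they are independent and uniformly distributed in $\epsilon(H)$. So almost surely, for every $j$ and every edge $e$ of $X_j$, some $\epsilon_k$ is nontrivial on the variable of $e$ and trivial on all the other edge variables.

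Take $z\in L(j)$ and $e\in E$ from Lemma \ref{lem:loops}, and choose such a $k$. Let $\Delta$ act through $\pi_j(\epsilon_k)$ on the functions supported on the orbit of $z$. There are no nonzero invariant vectors, because $\epsilon_k(\beta(w_e,z))\ne1$. On the other hand, a generator $w_i$ changes the constant function at no more than $|w_i|$ of the at least $cd^j$ points of the orbit. So these representations, as $j$ varies, do not have a gap. Each of them factors through some $\Delta_n$. Hence the Cayley graphs of the groups $\Delta_n$ are not expanders.
\end{proof}

\section{The analogy with arithmetic groups}\label{sec:arith}

\subsection{The role of perfectness}
In the arithmetic example of the introduction, every open subgroup of $\SL_2(\Z_p)$ has finite abelianization. The group $W$ has this property exactly when $H$ is perfect. Theorem \ref{thm:cayley} shows that this is the only obstruction to carrying over both strong and super-strong approximation, with non-cyclic subgroups in the place of Zariski dense ones. When the obstruction is present, Theorem \ref{thm:index} measures its size.

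\subsection{What is not proved}
For the Schreier graphs we have obtained the optimal spectral bound. For the Cayley graphs we have obtained a gap, but not its optimal value. It is natural to ask whether, for perfect $H$, almost surely $\norm{\rho(f)}\to\norm{\lambda(f)}$ for all $f\in\C F$ as $\rho$ runs through the irreducible representations of $W$. Our argument does not show this. The passage from pairs of vertices to a whole level loses a constant at each use of Lemma \ref{lem:tensor}. The decoupling of Section \ref{lem:decouple} cannot replace it, since a step that moves every vertex of the level cannot avoid the colored edges that carry its label.

\end{document}
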